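\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Ru}{\mathrm{Ru}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Hamiltonian diffeomorphisms which are not commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study single commutators of compactly supported Hamiltonian
diffeomorphisms. We prove that the Ruelle invariant of a commutator in
$\R^{2n}$ is at most $n/2$ times the volume of the set moved by the
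commutator, however large the supports of the two factors are, and that the
constant $n/2$ is optimal. As a consequence, the kernel of the Calabi
homomorphism of $\R^{2n}$ is a simple group of commutator width exactly two.
More generally, Banyaga's simple group contains an element which is not a
commutator for every symplectic manifold with discrete periods. We also show
that the infinite braid group has commutator width two.
\end{abstract}

\maketitle

\section{Introduction}
The {\it commutator width} of a group is the least $k\le\infty$ such that every
element of its commutator subgroup is a product of $k$ commutators
$[a,b]=aba^{-1}b^{-1}$. Ore's problem, for a given non-abelian simple group,
asks whether the width is one. This is so for all the finite ones \cite{LOST},
and for the identity component of the homeomorphism group of a sphere
\cite{Tsuboi}; see also \cite{BV}. Simple groups of finite width greater than
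one were constructed by Muranov \cite{Muranov}.

Let $(M,\omega)$ be a connected symplectic manifold without boundary, of
dimension $2n\ge2$. We write $\Ham(M)$ for its group of compactly supported
Hamiltonian diffeomorphisms, and $G(M)$ for the commutator subgroup of $\Ham(M)$.
By Banyaga's theorem \cite{Banyaga}, $G(M)$ is a non-abelian simple group. It is
all of $\Ham(M)$ when $M$ is closed, and it is the kernel of the Calabi
homomorphism when $M$ is a ball or $\R^{2n}$. Barge and Ghys \cite{BG} showed
that $G(M)$ has infinite width when $M$ is a ball. The same is known for closed
surfaces, complex projective spaces and a number of other closed manifolds; see
\cite{Entov, EP03, GG04} and the discussion in \cite{BIP}. These results are
proved by constructing quasimorphisms. For $\R^{2n}$ that method gives nothing.
Indeed, stable commutator length vanishes on $G(\R^{2n})$ \cite{Kotschick}, and
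by a theorem of Burago, Ivanov and Polterovich \cite{BIP} the width is at most
two. As far as we know, it has remained undecided whether it is one or two, for
any $n$.

Here we show that it is two, for every $n$ (Corollary \ref{width}). The
obstruction is a sharp inequality for the Ruelle invariant of a commutator,
which involves only the volume of the set moved by the commutator (Theorem
\ref{main}). It does not require a quasimorphism on $\Ham(M)$, and it gives a
negative answer to Ore's problem for $G(M)$ whenever the periods of $\omega$
form a discrete subgroup of $\R$ (Theorem \ref{ore}). This covers all exact
symplectic manifolds, and all complex projective manifolds with a Hodge form.
The commutator subgroup of the infinite braid group was likewise known to have
width at most two \cite{BIP, BK}, and we show that its width is two (Corollary
\ref{braidwidth}).

The invariant which we use is due to Ruelle \cite{Ruelle} and Barge--Ghys
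\cite{BG} in Euclidean space, and to Shelukhin \cite{Shelukhin} on closed
manifolds. The closest earlier work is that of Kawasaki \cite{Kawasaki}, who
showed that in $\R^{2n}$ it is a quasimorphism relative to the fragmentation
norm, in the sense originating in \cite{EP06}, and used this to construct
stably unbounded norms. Signatures were used for the same purpose in the
infinite braid group in \cite{BK, Kimura}. Step 1 of our proof is a form of this
relative estimate, with the volume of the moved set and the best constant. We
combine it with the observation, used in \cite{Tsuboi, BV} to construct
commutators, that $f$ is a commutator exactly when $fb$ is conjugate to $b$ for
some $b$.

Section \ref{s:ruelle} defines the rotation number of a Hamiltonian isotopy.
Theorems \ref{main} and \ref{ore} are stated in Section \ref{s:statement}, and
Section \ref{s:proof} proves them and derives the corollaries. Section
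\ref{s:braid} treats braids. The example in Section \ref{s:example} shows that
the constant in Theorem \ref{main} is optimal.

\section{The rotation number of a Hamiltonian isotopy}\label{s:ruelle}
Section \ref{s:linear} recalls a classical bounded cocycle on linear symplectic
maps (cf.\ \cite{GW, BG}). In Section \ref{s:iso} we use it to define the
rotation number. Up to normalization the invariant is that of
\cite{BG, Shelukhin}. We include the proofs, since we need exact constants and
open manifolds.

\subsection{Linear symplectic maps}\label{s:linear}
Consider symplectic vector spaces of dimension $2n$, each with a compatible
complex structure $J$ and the norm $\|v\|^2=\omega(v,Jv)$. A linear symplectic
isomorphism $A$ between two of them is a sum $A=P_A+Q_A$ of a complex linear and
an antilinear map. From $\omega(Av,AJv)=\omega(v,Jv)$ we get
\[
\|P_Av\|^2-\|Q_Av\|^2=\|v\|^2 .
\]
Hence $P_A$ is invertible and $\|Q_AP_A^{-1}\|<1$. The antilinear part of the
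equation $AA^{-1}=1$ gives $P_A^{-1}Q_A=-Q_{A^{-1}}P_{A^{-1}}^{-1}$, so that also
$\|P_A^{-1}Q_A\|<1$. Let
\[
u(A)=\det P_A/\|\det P_A\|,
\]
a unitary map between the top complex exterior powers.

For composable $A$ and $B$ we have $P_{AB}=P_A(1+Z)P_B$, where
$Z=P_A^{-1}Q_AQ_BP_B^{-1}$ is complex linear and $\|Z\|<1$. Put
\[
\eps(A,B)=\frac1{2\pi}\,\mathrm{Im}\,\mathrm{tr}\log(1+Z).
\]
This depends smoothly on $A$ and $B$, is additive under direct sums, and
vanishes when $A$ or $B$ is complex linear. The $n$ eigenvalues of $1+Z$ have
positive real part. Therefore
\begin{equation}\label{eps}
u(AB)=e^{2\pi i\eps(A,B)}u(A)u(B),\qquad |\eps(A,B)|<n/4 .
\end{equation}

\subsection{Hamiltonian isotopies}\label{s:iso}
We use the volume form $\vol=\omega^n/n!$ and the convention
$\iota_X\omega=dH$. Hamiltonians are normalized to have compact support if $M$
is open, and mean zero if $M$ is closed. Let $\cP$ be the group of smooth
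compactly supported Hamiltonian isotopies $g=(g_t)_{0\le t\le1}$ with $g_0=\id$,
multiplied pointwise in $t$. We call $g$ a {\it loop} if $g_1=\id$. For
$f\in\Ham(M)$ and $g\in\cP$ we put
\[
|f|=\vol\{x\in M\mid f(x)\ne x\},\qquad |g|=|g_1| .
\]
This quantity is finite and invariant under conjugation, and $|f^k|\le|f|$.

Fix a compatible almost complex structure $J$ on $M$, and let $\Lambda\to M$ be
the unit circle bundle of $\bigwedge^n_{\C}TM$. Choose a connection form $\alpha$
on $\Lambda$, with value $1$ on the generator of the $\R/\Z$-action. Then
$d\alpha$ is the pull-back of a closed form $\eta$ on $M$ with integral periods.

Let $\hat\cP$ be the group of smooth compactly supported isotopies $k=(k_t)$ of
circle bundle automorphisms of $\Lambda$, with $k_0=\id$, which cover an element
$g$ of $\cP$. If $Y_t$ is the vector field generating $k$, and $H_t$ is the
Hamiltonian of $g$, we put
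\begin{equation}\label{chi}
\chi(k)=\frac1{n!}\int_0^1dt\int_M
\big(\alpha(Y_t)\,\omega^n-nH_t\,\eta\wedge\omega^{n-1}\big).
\end{equation}

\begin{lem}\label{hom}
The map $\chi\colon\hat\cP\to\R$ does not depend on $\alpha$, and it is a
homomorphism.
\end{lem}

\begin{proof}
Two connections differ by a 1-form $\beta$ on $M$. If $\iota_X\omega=dH$, then
$\beta(X)\omega^n=n\beta\wedge dH\wedge\omega^{n-1}$, and by Stokes' theorem this
has the same integral as $nH\,d\beta\wedge\omega^{n-1}$. Thus the inner integral
in (\ref{chi}) does not depend on $\alpha$.

With primes denoting the data of $k'$, the product $kk'$ is generated by
$Y_t+(k_t)_*Y'_t$ and has Hamiltonian $H_t+H'_t\circ g_t^{-1}$. After pulling back
by $g_t$, the contribution of the second summands is the inner integral for $k'$,
computed with the connection $k_t^*\alpha$. Hence $\chi(kk')=\chi(k)+\chi(k')$.
\end{proof}

Every $g\in\cP$ has the lift $\hat g=(u(Dg_t))\in\hat\cP$. We put
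$\nu(g)=\chi(\hat g)$.

\begin{lem}\label{defect}
For $g,h\in\cP$ we have
\begin{equation}\label{cobound}
\nu(gh)-\nu(g)-\nu(h)=\int_M\eps\big(Dg_1(h_1(x)),Dh_1(x)\big)\,\vol ,
\end{equation}
and consequently
\begin{equation}\label{local}
|\nu(gh)-\nu(g)-\nu(h)|\le\frac n4\min\{|g|,|h|\}.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{eps}) we have $\widehat{gh}=\hat g\,\hat h\,r$, where $r_t$ rotates the
fiber over $x$ by $\eps(Dg_t(h_t(x)),Dh_t(x))$ turns. This number is zero at
$t=0$, so $\chi(r)$ is the right hand side of (\ref{cobound}). Now apply Lemma
\ref{hom}.

The differential of a diffeomorphism is the identity at each Lebesgue density
point of its fixed set. So the integrand in (\ref{cobound}) vanishes for almost
every $x$ such that $h_1$ fixes $x$ or $g_1$ fixes $h_1(x)$. Since $h_1$
preserves volume, (\ref{local}) follows from (\ref{eps}).
\end{proof}

By (\ref{local}), the sequence $\nu(g^k)$ is additive in $k\ge1$ up to a bounded
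error. Hence the following limit exists.

\begin{df}
The {\it rotation number} of $g\in\cP$ is
$\rho(g)=\lim_{k\to\infty}\nu(g^k)/k$.
\end{df}

Clearly $\rho(g^k)=k\rho(g)$ for $k\ge1$. By (\ref{local}) we have
$|\nu(g^k)-k\nu(g)|\le(k-1)\frac n4|g|$, and $\nu(hg^kh^{-1})-\nu(g^k)$ is bounded
independently of $k$. Therefore
\begin{equation}\label{rho}
|\rho(g)-\nu(g)|\le\frac n4|g|,\qquad \rho(hgh^{-1})=\rho(g).
\end{equation}

On $\R^{2n}=\C^n$ we always take the standard $J$ and the trivial connection.
Then $\nu(g)$ is the integral over $x$ of the number of turns made by the path
$t\mapsto u(Dg_t(x))\in S^1$. The integrand is the unique compactly supported
continuous lift of $u(Dg_1)\colon\R^{2n}\to\R/\Z$ to $\R$. Thus $\nu(g)$ and
$\rho(g)$ depend only on $g_1$. We write $\nu(g_1)=\nu(g)$, and we call
$\Ru(g_1)=\rho(g)$ the {\it Ruelle invariant} of $g_1$. By (\ref{cobound}), it is
additive for diffeomorphisms with disjoint supports.

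\begin{ex}\label{radial}
Let $B=\{z\in\C^n\mid\pi\|z\|^2<s_0\}$. Choose a smooth function $r$ with compact
support in $(0,s_0)$ such that
\[
\int r(s)s^n\,ds=0,\qquad
\kappa:=\frac n{(n-1)!}\int r(s)s^{n-1}\,ds>0 .
\]
This is possible because $s^n$ and $s^{n-1}$ are linearly independent. The
Hamiltonian $H(z)=\int_{\pi\|z\|^2}^\infty r(s)\,ds$ has compact support in $B$,
and its flow is
\[
f_t(z)=e^{2\pi i\,t\,r(\pi\|z\|^2)}z .
\]
The ball $\{\pi\|z\|^2\le s\}$ has volume $s^n/n!$, so
$\int H\,\vol=\frac1{n!}\int r(s)s^n\,ds=0$. Hence $f_t\in G(B)$ for all $t$.

For $z\ne0$, the differential $Df_t(z)$ is the scalar $e^{2\pi itr(\pi\|z\|^2)}$
times a map which is a shear on the line $\C z$ and the identity on its
orthogonal complement. The complex linear part of a shear is a number with real
part $1$. So $u(Df_\tau(z))$ makes $ntr(\pi\|z\|^2)$ turns during
$0\le\tau\le t$, up to an error less than $1/4$. Integrating and passing to the
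limit, we obtain $\Ru(f_t)=\kappa t$ for $t\ge0$.
\end{ex}

\section{Commutators with small support}\label{s:statement}
We can now state our results. The right hand sides in the first theorem do not
involve $|a|$ or $|b|$.

\begin{thm}\label{main}
For every $(M,\omega)$ and all $a,b\in\cP$ we have
\[
|\rho([a,b])|\le\frac n2\,\big|[a,b]\big| .
\]
In particular, if $f$ is a commutator of two elements of $\Ham(\R^{2n})$, then
\begin{equation}\label{mw}
|\Ru(f)|\le\frac n2\,\vol\{x\mid f(x)\ne x\}.
\end{equation}
For no $n$ can the constant $n/2$ in $(\ref{mw})$ be lowered.
\end{thm}

\begin{thm}\label{ore}
Let $(M,\omega)$ be closed or open, and suppose that $\omega(H_2(M;\Z))$ is a
discrete subgroup of $\R$. Then every non-empty open subset of $M$ supports an
element of $G(M)$ which is not a commutator of two elements of $\Ham(M)$.
\end{thm}

The elements in Theorem \ref{ore} are autonomous; they are the maps of Example
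\ref{radial}, placed in a small Darboux ball.

\section{Proof of Theorems \ref{main} and \ref{ore}}\label{s:proof}
The inequalities of Theorem \ref{main} are proved in Steps 1 and 2, and the
optimality of the constant is left to Section \ref{s:example}. Steps 3 to 5
prove Theorem \ref{ore}.

\medskip
{\bf Step 1}. \
We show that for all $f,g\in\cP$,
\begin{equation}\label{key}
|\rho(fg)-\rho(f)-\rho(g)|\le\frac n2|f| .
\end{equation}
Put $f^{(j)}=g^jfg^{-j}$. Then $|f^{(j)}|=|f|$ and
\[
(fg)^k=f^{(0)}f^{(1)}\cdots f^{(k-1)}g^k .
\]
Remove the factors $f^{(j)}$ one at a time, starting from the left. By
(\ref{local}), each removal gives an error of at most $\frac n4|f|$. Thus
\[
\Big|\nu((fg)^k)-\sum_{j=0}^{k-1}\nu(f^{(j)})-\nu(g^k)\Big|\le k\,\frac n4|f| .
\]
By (\ref{rho}), each $\nu(f^{(j)})$ is within $\frac n4|f|$ of
$\rho(f^{(j)})=\rho(f)$. Dividing by $k$ and letting $k\to\infty$, we obtain
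(\ref{key}).

\medskip
{\bf Step 2}. \
Let $c=[a,b]$. Then $cb=aba^{-1}$, and so $\rho(cb)=\rho(b)$ by (\ref{rho}). Now
(\ref{key}), with $f=c$ and $g=b$, gives $|\rho(c)|\le\frac n2|c|$. For
$M=\R^{2n}$ this is (\ref{mw}).

\medskip
{\bf Step 3}. \
On a general manifold, $\rho$ depends on the isotopy. If $\ell\in\cP$ is a loop,
then $|\ell|=0$, so (\ref{rho}) and (\ref{key}) give
\begin{equation}\label{loop}
\rho(\ell g)=\nu(\ell)+\rho(g)\qquad(g\in\cP).
\end{equation}
After multiplying $\omega$ by a positive constant, which does not change
$\Ham(M)$, we may assume that $\omega$ has integral periods. We claim that there
is $\delta>0$ such that
\begin{equation}\label{periods}
\nu(\ell)\in\delta\Z\quad\text{for every loop }\ell .
\end{equation}

In this step let $M$ be closed. We identify $\nu(\ell)$ with a characteristic
number of \cite{LMP}, as in \cite{Shelukhin}. Reparametrizing does not change
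$\nu(\ell)$, so we may assume that $\ell$ is stationary near $t=0$ and $t=1$.
Then $k=\hat\ell$ is a smooth loop parametrized by $S^1=\R/\Z$. Let $Y_t$ and $H_t$
be as in (\ref{chi}).

Take two discs $D_\pm$, and glue $D_+\times M$ to $D_-\times M$ by sending
$(t,x)\in\partial D_+\times M$ to $(t,\ell_t(x))$. This gives a bundle $E\to S^2$
with fiber $M$. Gluing in the same way by $k_t$ gives a circle bundle over $E$.
Over $D_-\times M$ we use the forms $\omega$ and $\alpha$. In the coordinates of
$D_+\times M$, near the boundary, they become $\omega+d\lambda$ and $\alpha+\beta$,
where
\[
\lambda=-(H_t\circ\ell_t)\,dt,\qquad
\beta=(k_t^*\alpha-\alpha)+(\alpha(Y_t)\circ\ell_t)\,dt .
\]
Let $\varphi$ be a radial function on $D_+$, equal to $0$ near the center and to
$1$ near the boundary. The formulas
\[
\Omega=\omega+d(\varphi\lambda),\qquad C=\eta+d(\varphi\beta)
\qquad\text{on }D_+\times M
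\]
extend $\omega$ and $\eta$ to closed 2-forms on $E$. The form $C$ is the curvature
of a connection on the circle bundle, so it has integral periods.

The form $C\wedge\Omega^n$ vanishes on $D_-\times M$. On $D_+\times M$ it is the
differential of
\[
\varphi\beta\wedge\omega^n+
C\wedge\varphi\lambda\wedge\sum_{j=0}^{n-1}\Omega^j\wedge\omega^{n-1-j}.
\]
On the boundary we have $\lambda\wedge\Omega=\lambda\wedge\omega$ and
$C\wedge\lambda=\ell_t^*\eta\wedge\lambda$, because $\lambda$ is a multiple of
$dt$. Stokes' theorem and (\ref{chi}) therefore give
\begin{equation}\label{char}
\int_EC\wedge\Omega^n=n!\,\nu(\ell).
\end{equation}
In the same way,
$\int_E\Omega^{n+1}=(n+1)\int_{S^1\times M}\lambda\wedge\omega^n$, and this is zero
because $H_t$ has mean zero.

Let $F\in H^2(E;\R)$ be the Poincar\'e dual of a fiber. By the Wang sequence, the
kernel of $F\colon H_2(E;\Z)\to\Z$ is the image of $H_2(M;\Z)$, and $\Omega$ takes
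integer values there. Hence $[\Omega]=v+sF$ for some $s\in\R$ and some class $v$
with integral periods. Put $V=\int_M\omega^n$, a positive integer. Since $F^2=0$,
we have
\[
0=\int_Ev^{n+1}+(n+1)sV,\qquad
n!\,\nu(\ell)=\int_E[C]\,v^n+ns\int_M\eta\wedge\omega^{n-1}.
\]
The three integrals are integers. Thus (\ref{periods}) holds with
$\delta=1/((n+1)!\,V)$.

\medskip
{\bf Step 4}. \
Now let $M$ be open. Choose a compact connected submanifold $N\subset M$ of
codimension zero whose interior contains the supports of all the $H_t$. Let $W$
be the double of $N$, oriented like its first half. Take a smooth map $W\to N$
which is the identity near the copy of these supports in the first half. Pull
back $\omega$, $\Lambda$ and $\alpha$ to $W$, and let $\ell_t$ and $k_t$ act on
the first half only.

The construction of $E$, $\Omega$ and $C$ and the proof of (\ref{char}) did not
use the non-degeneracy of $\omega$, so they apply with $W$ as the fiber. A point
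of the second half defines a section of $E$ on which $\Omega$ vanishes. This
section and the image of $H_2(W;\Z)$ generate $H_2(E;\Z)$. Hence $\Omega$ has
integral periods, and (\ref{periods}) holds with $\delta=1/n!$.

\medskip
{\bf Step 5}. \
The number $\delta$ does not depend on $J$. In the given open set, choose a
Darboux chart containing the closure of a ball $B$ as in Example \ref{radial},
so small that $n\,\vol(B)<\delta$. Choose $J$ to be standard and $\alpha$ to be
trivial over $B$. The Hamiltonian $H$ of Example \ref{radial} has compact support
in $B$ and integral zero. So it is normalized on $M$, and the rotation number of
its flow is the same in $M$ as in $\R^{2n}$. Put $T=\delta/(2\kappa)$ and
$g=(f_{tT})_{0\le t\le1}$. Then
\[
g_1\in G(B)\subset G(M),\qquad \rho(g)=\delta/2 .
\]

Suppose that $g_1$ is a commutator in $\Ham(M)$. Joining its two factors to the
identity, we obtain $a,b\in\cP$ such that $\ell=[a,b]g^{-1}$ is a loop. By
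(\ref{loop}) and (\ref{periods}) we have $\rho([a,b])\in\delta/2+\delta\Z$. Hence,
by Step 2,
\[
\frac\delta2\le|\rho([a,b])|\le\frac n2|g_1|\le\frac n2\vol(B)<\frac\delta2 ,
\]
which is a contradiction. This proves Theorem \ref{ore}. \qed

\medskip
For upper bounds we use the following result \cite[Theorem 2.2]{BIP}. Let $K$ be
a subgroup of a group $G$, and suppose that for some $\phi\in G$ the subgroups
$\phi^iK\phi^{-i}$, $0\le i\le m$, commute pairwise. Then every product of $m$
commutators of elements of $K$ is a product of two commutators in $G$.

\begin{cor}\label{width}
For every $n\ge1$, the simple group $G(\R^{2n})$ has commutator width exactly
two. The same holds for $G(N\times\R^2)$ whenever $N$ is a connected symplectic
manifold with discrete periods.
\end{cor}

\begin{proof}
Put $M=N\times\R^2$; the first assertion is the case $N=\R^{2n-2}$. The width is
at least two by Theorem \ref{ore}. As $G(M)$ is perfect, any of its elements is a
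product of some number $m$ of commutators of elements of $G(M)$. Let $K$ be the
subgroup generated by these elements. It is supported in a compact set $L$.
Cutting off a translation of the factor $\R^2$, we get $\psi\in\Ham(M)$ such that
$L,\psi(L),\dots,\psi^m(L)$ are disjoint. In the same way we get
$\tau\in\Ham(M)$ which displaces the support of $\psi$ from itself. Then
$\phi=[\psi,\tau]\in G(M)$ agrees with $\psi$ on the support of $\psi$, and the
result just quoted applies.
\end{proof}

\begin{cor}
The elements which are not commutators are dense in $G(\R^{2n})$, both for the
$C^0$ metric and for Hofer's metric.
\end{cor}

\begin{proof}
Let $g\in G(\R^{2n})$, and take a unit cube disjoint from its support. By Example
\ref{radial}, the interior of the cube supports a mean zero Hamiltonian whose
time-one map $f$ satisfies $\Ru(f)>|\Ru(g)|+\frac n2(|g|+1)$. Divide the cube into
$k^{2n}$ equal cubes, and place in each a copy of $f$ conjugated by a dilation of
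ratio $1/k$. The product $f_{(k)}$ of the copies lies in $G(\R^{2n})$, and
$\Ru(f_{(k)})=\Ru(f)$. Thus $gf_{(k)}$ violates (\ref{mw}). Finally, $f_{(k)}$
moves points by $O(1/k)$, and it has a Hamiltonian of oscillation $O(1/k^2)$.
\end{proof}

\begin{rem}
The hypothesis on periods is used only to obtain (\ref{periods}). We do not know
whether Theorem \ref{ore} holds when the values of $\nu$ on loops are dense in
$\R$.
\end{rem}

\section{Commutators of braids}\label{s:braid}
Let $B_\infty$ be the union of the braid groups $B_2\subset B_3\subset\cdots$. In
the following analogue of (\ref{mw}), the number of strings takes the place of
the volume. The proof uses the surfaces covering a standard torus in 4-space
which were studied by Nakamura \cite{Nakamura}, with a disc removed from the
torus.

\begin{thm}\label{braid}
Suppose that $\beta\in B_m$ is a commutator in $B_\infty$. Then the closure of
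$\beta$ bounds a smooth oriented surface in the 4-ball which has Euler
characteristic $-m$ and no closed components.
\end{thm}

\begin{proof}
Write $\beta=[a,b]$ with $a,b\in B_N$ and $N\ge m$. Let $T\times D^2$ be a tubular
neighborhood of a standard torus $T\subset S^4$, let $d\subset T$ be a disc, and
put $T_0=T-\mathrm{Int}\,d$. The pair $(a,b)$ defines a homomorphism from the free
group $\pi_1(T_0)$ to $B_N$. This is the monodromy of a surface
$S\subset T_0\times D^2$ which is an unbranched $N$-fold covering of $T_0$. Its
Euler characteristic is $-N$.

The surface $S$ lies in the 4-ball $S^4-\mathrm{Int}(d\times D^2)$. With suitable
orientations, its boundary is the closure of $[a,b]\in B_N$ in the standard solid
torus $\partial d\times D^2\subset\partial(d\times D^2)$. This link is the split
union of the closure of $\beta\in B_m$ and a trivial link of $N-m$ components. Add
a collar to the 4-ball, and cap off the trivial link by disjoint discs in the
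collar. The resulting surface has Euler characteristic $-m$. Each capped circle
covers $\partial d$ once, so every closed component is an unbranched covering of
$T$, and hence a torus. Deleting these components does not change the Euler
characteristic.
\end{proof}

\begin{cor}\label{braidwidth}
The groups $B_\infty$ and $[B_\infty,B_\infty]$ have commutator width exactly
two.
\end{cor}

\begin{proof}
The upper bound follows from \cite[Theorem 2.2]{BIP}, as explained in \cite{BK}.
Let $\gamma=\sigma_1^{-4}\sigma_2\sigma_1^2\sigma_2$, a pure 3-braid of exponent
sum zero. The signatures of the closures of $\gamma^p\sigma_1\sigma_2$ are
unbounded as $p\to\infty$; see \cite[Section 1]{BK} and \cite{GG05}. A crossing
change alters the signature by at most two. So the closures of
$\beta_p=\gamma^p\sigma_1\sigma_2^{-1}\in[B_3,B_3]$ are knots of unbounded
signature, and hence of unbounded four-ball genus. By Theorem \ref{braid}, if
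$\beta_p$ is a commutator in $B_\infty$, then this genus is at most two.
\end{proof}

\section{Example}\label{s:example}
We complete the proof of Theorem \ref{main} by constructing commutators for which
the ratio of the two sides of (\ref{mw}) tends to one. Consider the matrices
\[
A=\begin{pmatrix}1&1\\1&2\end{pmatrix},\quad
B=\begin{pmatrix}1&-1\\-1&2\end{pmatrix},\quad
[A,B]=-\begin{pmatrix}1&0\\6&1\end{pmatrix}.
\]
They act on the torus $\R^2/\Z^2$, which we identify with $Q=(0,1)^2$ up to a null
set.

Finitely many segments cut $Q$ into convex polygons on which the action of $A$ is
affine, with disjoint images in $Q$. In the interior of each polygon choose a
smooth closed disc, so that the discs have total area greater than $1-1/j$. By
isotopy extension and Moser's lemma, some compactly supported area-preserving
diffeomorphism of $Q$ agrees with $A$ on these discs. Like every such
diffeomorphism of $Q$, it is generated by a Hamiltonian $H_t$ with compact support
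in $Q$. Multiply $\sum_{i=1}^nH_t(z_i)$ by a function which is $1$ near the
closure of $Q^n\subset\R^{2n}$ and is supported in a cube $U_j$ of volume $1+1/j$.
This Hamiltonian generates $a_j\in\Ham(\R^{2n})$, which acts on $Q^n$ as the
product of $n$ copies of the diffeomorphism of $Q$. Define $b_j$ from $B$ in the
same way.

Let $\mathbb F$ be the free group on two letters. For $w\in\mathbb F$, put
$w_j=w(a_j,b_j)$ and $\bar w=w(A,B)$. All the maps involved preserve volume. So
for fixed $w$ we have $Dw_j=\bar w^{\oplus n}$ on $U_j$, outside a set whose volume
tends to zero. Since $\eps$ is bounded, (\ref{cobound}) gives
\[
\lim_{j\to\infty}\big(\nu((vw)_j)-\nu(v_j)-\nu(w_j)\big)=n\,\eps(\bar v,\bar w)
\qquad(v,w\in\mathbb F).
\]
Choose paths in $SL(2,\R)$ from the identity to $A$ and to $B$. Then each $w$
determines a path ending at $\bar w$. Let $\theta(w)$ be the number of turns made
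by $u$ along it. By (\ref{eps}) and continuity,
\[
\theta(vw)-\theta(v)-\theta(w)=\eps(\bar v,\bar w).
\]
Hence $e_j(w)=\nu(w_j)-n\theta(w)$ satisfies $e_j(vw)-e_j(v)-e_j(w)\to0$. In
particular $e_j(w)+e_j(w^{-1})\to0$. The letters of a word in
$[\mathbb F,\mathbb F]$ can be matched in inverse pairs, and so
\begin{equation}\label{limit}
\lim_{j\to\infty}\nu(w_j)=n\,\theta(w)\qquad(w\in[\mathbb F,\mathbb F]).
\end{equation}

Let $c\in\mathbb F$ be the commutator of the two letters. Since $\bar c$ is $-1$
times a shear, its path is homotopic, with fixed ends, to the product of a
rotation through $q+\frac12$ turns and a path of shears, for some $q\in\Z$. The
rotation ends at $-1$, so it is central in the universal cover of $SL(2,\R)$.
Along a path of shears the complex linear part has real part $1$. Therefore
\[
\big|\theta(c^k)-k(q+\tfrac12)\big|<\tfrac14\qquad(k\ge1).
\]
On the other hand, (\ref{rho}) and $\vol(U_j)\le2$ give
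$|k\,\Ru(c_j)-\nu(c_j^k)|\le n/2$. Applying (\ref{limit}) to $w=c^k$, we obtain
\[
\limsup_{j\to\infty}\big|\Ru(c_j)-n(q+\tfrac12)\big|\le\frac{3n}{4k}
\]
for every $k$. Thus $|\Ru([a_j,b_j])|$ converges to $n|q+\frac12|\ge n/2$, while
$[a_j,b_j]$ moves a set of volume at most $1+1/j$. Hence the constant in
(\ref{mw}) cannot be lowered. \qed

\end{document}
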